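\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\nn{\mathbb N}
\newcommand\zz{\mathbb Z}
\newcommand\rr{\mathbb R}
\newcommand\cc{\mathbb C}
\newcommand\hh{\mathcal H}
\newcommand\dd{\mathcal D}
\newcommand\dbar{\overline\partial}
\def\epsilon{\varepsilon}
\def\phi{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\inter}{\operatorname{int}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Global irregularity without analytic discs]%
{Global irregularity of the Bergman projection on a domain without analytic discs in the boundary}
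\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a bounded pseudoconvex domain $\Omega\subset\mathbb C^2$ whose boundary is
$C^\infty$--smooth and contains no analytic disc, and whose Bergman projection does not preserve
$C^\infty(\overline\Omega)$. Hence the absence of discs does not imply global regularity in the
$\overline\partial$--Neumann problem. This answers a question of E.~J.~Straube.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\cc^n$ be a bounded pseudoconvex domain with smooth ($C^\infty$) boundary.
We write $P_\Omega$ for its Bergman projection and $W^s(\Omega)$ for the $L^2$--Sobolev spaces.
An operator is \emph{globally regular} if it preserves smoothness up to the boundary.
If the $\dbar$--Neumann operator $N$ on $(0,1)$--forms is globally regular, then so is
$P_\Omega=I-\dbar^*N\dbar$.

Our subject is a problem stated by E.~J.~Straube in his ICM address \cite[Section~2.2]{bib:str}:
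\textit{for $\Omega\subset\cc^2$, does the absence of analytic discs in $\partial\Omega$ imply
global regularity?} As far as we know, it has remained open.

Global regularity holds when $N$ is compact \cite{bib:koh-nir}, in particular under Catlin's
property~(P) \cite{bib:cat}. In $\cc^2$ it also holds when the Diederich--Forn\ae ss index is one
\cite{bib:liu-str}. It fails on the worm domains of \cite{bib:die-for}: after work of C.~Kiselman
\cite{bib:kis}, D.~Barrett \cite{bib:bar1} proved that their Bergman projections do not preserve
$W^s$ for large $s$, and M.~Christ \cite{bib:chr} proved that they are not globally regular.
The cause is an annulus lying in the boundary; for other Riemann surfaces see \cite{bib:bar2}.

For compactness the role of discs is understood better. P.~Matheos found a Hartogs domain in
$\cc^2$ without discs in the boundary on which $N$ is not compact (see \cite{bib:fu-str} and
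\cite{bib:chr-fu}). Recently Q.~Wang, Y.~Yuan and X.~Zhang \cite{bib:wyz} found a domain in $\cc^3$
with such a disc on which $N$ is compact.

We work with domains of the following kind. Write $z=x+iy$, let $\Sigma=\{|x|<1\}$, and put
\[
\gamma(z,w)=(z+i,2w),\qquad (z,w)\in\Sigma\times\cc .
\]
The map $(z,w)\mapsto(e^{2\pi z},2^{iz}w)$ identifies $(\Sigma\times\cc)/\gamma$ with an open subset
of $\cc^2$. A function $F$ is called \emph{homogeneous} if $F\circ\gamma=2F$. Our domains are
$\{\rho<0\}/\gamma$ with $\rho$ homogeneous, and on the relevant part of the boundary
$\rho=\Im w+\Phi(z)$ with $\Phi$ subharmonic.

Theorem~\ref{thm:main} answers the question in the negative: one of these domains has no disc in
the boundary, and its Bergman projection sends some smooth function outside some $W^s$.
On the way we obtain a criterion for global irregularity (Proposition~\ref{prop:criterion}),
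which is proved by writing down a singular solution instead of using a priori estimates as in
\cite{bib:chr}.

The treatment of point masses is partly inspired by P.~Jucha's paper \cite{bib:juc} on the dimension of Bergman spaces of
Hartogs domains. There, an expansion in the fiber variable leads to one dimensional problems whose
weights are multiples of one subharmonic function. The integral parts of its point masses are
absorbed into a holomorphic function, and a lemma on fractional parts decides the outcome.
Here the expansion is the Fourier transform in $\Re w$. We destroy the discs by placing masses of
$\Delta\Phi$ on a dense family of tiny holes, as in \cite{bib:fu-str, bib:chr-fu}, and we absorb
these masses into a holomorphic change of $w$. The masses are powers of two. Therefore, as long as
there are finitely many holes, a leaf of the boundary closes up into a Riemann surface with many
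sheets. A lemma on fractional parts (Lemma~\ref{lem:number}) shows that this surface causes
irregularity at a Sobolev level \emph{which does not depend on the number of holes}.
That nearly integral masses are invisible was used by Christ and Fu \cite{bib:chr-fu} to disprove
compactness, and the Fourier analysis of a flattened worm goes back to \cite{bib:kis, bib:bar1}.

Because the Sobolev level is fixed, the following standard fact lets us pass to infinitely many holes.

\begin{lemma}\label{lem:stable}
Let $s,l\in\nn$ and $f\in C_0^\infty(\cc^n)$, and suppose that $P_\Omega f\notin W^s(\Omega)$.
Then there is a compact set $K\subset\Omega$ such that
$\|P_{\Omega'}f\|_{W^s(\Omega')}>l\|f\|_{C^l}$ for every domain $\Omega'$ with
$K\subset\Omega'\subset\Omega$.
\end{lemma}

\begin{proof}
Otherwise the inequality fails on domains $\Omega_\nu\subset\Omega$ which eventually contain any
given compact subset of $\Omega$. Extend $P_{\Omega_\nu}f$ by zero. A subsequence converges weakly
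in $L^2(\Omega)$ and locally uniformly to a holomorphic function $h\in W^s(\Omega)$. For holomorphic
$g\in L^2(\Omega)$ we have $\int_\Omega h\bar g=\lim\int_{\Omega_\nu}f\bar g=\int_\Omega f\bar g$.
So $h=P_\Omega f$, a contradiction.
\end{proof}

\section{Subharmonic functions with masses on small discs}

Put $\chi(u)=\exp(4u-1/u)$ for $u>0$ and $\chi(u)=0$ for $u\le0$. With $a=4+u^{-2}$ we have
$\chi'=a\chi$, $\chi''=(a^2-2u^{-3})\chi$ and $a^2\ge4u^{-3}$. Hence
\begin{equation}\label{eq:chi}
\chi''\ge\frac{(\chi')^2}{2\chi}\ge2\chi'>0\quad\text{on }(0,\infty).
\end{equation}
Call a smooth function $\psi\ge0$ of one complex variable \emph{tame} if
\[
\Delta\psi>0\quad\text{and}\quad|\nabla\psi|^2\le2\psi\Delta\psi\qquad\text{wherever }\psi>0 .
\]
By the Schwarz inequality a sum of tame functions is tame. By (\ref{eq:chi}), $\chi\circ r$ is tame
if $r$ is harmonic without critical points, and so is $\Phi_0=2^y\chi(|x|-\frac13)$. Define
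\[
R=4x^2+4^{-y}|w|^2,\qquad \rho_0=\Im w+\Phi_0(z)+2^y\chi(R-1).
\]

\begin{proposition}\label{prop:base}
The set $\Omega_0=\{\rho_0<0\}/\gamma$ is a bounded domain with closure in $\{R<2\}$, and
$d\rho_0\ne0$ on its boundary. The function $2^y\chi(R-1)$ is plurisubharmonic, strictly where $R>1$.
\end{proposition}

\begin{proof}
The function $2^{-y}\rho_0$ is a convex function of $(x,2^{-y}w)$. It is negative at $(0,-i/2)$ and
positive where $R\ge2$. This gives the first statement. Let $V=(V_z,V_w)$ and let $\mathcal L$
denote the complex Hessian. Completing a square and using (\ref{eq:chi}), we get for $R>1$
\[
\mathcal L\big(2^y\chi(R-1)\big)(V)\ge2^y\chi'(R-1)\big(\mathcal LR(V)-\tfrac18(\log2)^2|V_z|^2\big).
\]
Since $R=4x^2+|2^{iz}w|^2$, the form $\mathcal LR$ is positive definite and at least $2|V_z|^2$.
\end{proof}

A \emph{hole} is a closed disc $D\subset\{|x|<\frac13,\ 0<y<1\}$, or one of its translates $D+ij$,
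$j\in\zz$. Its \emph{slit} is the horizontal segment from its center to the line $x=1$.

\begin{proposition}\label{prop:hole}
For every closed disc $D\subset\{|x|<\frac13,\ 0<y<1\}$ there are homogeneous functions $h_D$,
$\psi_D$ with the following properties.
\begin{enumerate}
\item $h_D$ is holomorphic on $\Sigma$ without the slits of the holes $D+ij$. It continues along
all paths avoiding their centers, and it jumps by $\pm i2^j$ across the slit of $D+ij$.
Outside these holes $2^{-y}h_D$ is bounded.
\item $\psi_D$ is positive in the interiors of the holes $D+ij$ and zero elsewhere. It is smooth
off their centers and tame near their boundaries.
\item $\phi_D=\Re h_D+\psi_D$ is smooth and subharmonic on $\Sigma$ and nonnegative for
$|x|\le\frac34$. Moreover, $\Delta\phi_D>0$ in the interiors of the holes $D+ij$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $c$ be the center and $r$ the radius of $D$. Let $F$ map $\Sigma$ conformally onto the unit
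disc, with $F(c)=0$ and $F\to1$ as $y\to-\infty$. Off the slit of $D$ take the branch of $\log F$
which is $O(e^{\pi y/2})$ as $y\to-\infty$. Choose a smooth $\sigma:\rr\to\rr$ which equals $\chi$
on a neighborhood of $(-\infty,0]$, has $\sigma''>0$ on $(0,\infty)$, and is of the form
$u+c_1+c_2e^{-2u}$ for large $u$. Put
\[
h_D(z)=A\,2^{-iz}+\sum_{j\in\zz}\frac{2^j}{2\pi}\log F(z-ij),\qquad
\psi_D(z)=\sum_{j\in\zz}\frac{2^j}{2\pi}\,\sigma\Big(\log\frac r{|z-c-ij|}\Big).
\]
The first series converges because $e^{\pi/2}>2$. In $\phi_D$ the logarithmic poles cancel.
Since $\Re2^{-iz}=2^y\cos(x\log2)$, a large constant $A$ makes $\phi_D$ nonnegative.
\end{proof}

Next we choose the positions of the holes. Let $I=[-\frac18,\frac18]\subset\rr$ and
$\Pi=\{|x|<\frac14,\ -\frac14<y<1\}$. A \emph{step} is a path from a point of $I$ to a point of
$I+i$ which lies in $\Pi$ except for its end. Suppose that it avoids a disc $D$ with center $c$.
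It \emph{winds at most $M$ times} around $D$ if a continuous argument of $z-c$ stays within $2\pi M$
of its initial value. The signed number of crossings of the slit of $D$, defined by means of this
argument, is then at most $M+1$ in modulus at all times. We denote its final value by $n(D)$.
For the facts on Brownian motion used in this paper see \cite{bib:bas}.

\begin{proposition}\label{prop:holes}
There are finite families $\dd_k$ of holes in $\{0<y<1\}$, members $D_k\in\dd_k$ and numbers
$M_k$, $k\ge1$, as well as numbers $p_k\in(0,1)$, $k\ge0$, with the following properties.
\begin{enumerate}
\item The holes are pairwise disjoint, their union is dense in $\{|x|<\frac13,\ 0<y<1\}$, and
$D_k\subset\{|z-\frac i2|\le\frac1{100}\}$. A horizontal line through a center contains no other
center and is tangent to no hole.
\item\label{en:holes2} Call a step \emph{$l$--admissible} if, for all $m\le l$ and $D\in\dd_m$, it
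avoids $D$ and $D-i$ and winds at most $M_m$ times around each. Let $0\le k<l$. Prescribe the parity
of $n(D_l)$ and, if $k\ge1$, that of $n(D_k)$. Then Brownian motion, started at any point of $I$ and
stopped on leaving $\Pi$, is with probability at least $p_k$ an $l$--admissible step with these parities.
\end{enumerate}
\end{proposition}

\begin{proof}
We also construct closed discs $\Delta_0\supset\Delta_1\supset\cdots$, with
$\Delta_0=\{|z-\frac i2|\le\frac1{100}\}$, such that $\Delta_k$ is disjoint from the members of
$\dd_1,\dots,\dd_k$ and contains $D_{k+1}$. All radii will be at most $\frac1{100}$.

Suppose that $\dd_1,\dots,\dd_k$ and $\Delta_k$ are given. Consider the steps which avoid these
discs and their translates, wind at most $10$ times around each of them, and have prescribed
parities of $n(\Delta_k)$ and (if $k\ge1$) of $n(D_k)$. Such steps exist from every $z_0\in I$.
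Indeed, according to the parities, go from $z_0$ to $\Delta_k$, around it and back; do the same
for $D_k$; then go to $i$. Use segments, and pass each disc in the way along the shorter arc of a
slightly larger circle. A segment modified in this way is a graph over a line, so the argument
around any point off it varies by at most $2\pi$. By the support theorem and the compactness of $I$,
Brownian motion is such a step with probability at least some $2p_k>0$, for all $z_0$ and all parities.

Now choose finitely many new centers in general position, one of them in $\inter\Delta_k$, so that
every point of the rectangle is within $1/(k+1)$ of a new center or an old hole. Put
$\delta=2^{-k-3}\min(p_0,\dots,p_k)$. The new centers and their translates are not on $\rr$.
So, if the new radii are small, Brownian motion started in $I$ hits a new hole before leaving $\Pi$
with probability less than $\delta$. Until then the argument around a new center is a martingale
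with variance bounded independently of $z_0$. By Doob's inequality, for large $M_{k+1}\ge10$ the
probability of winding more than $M_{k+1}$ times around some new hole is less than $\delta$.
Let $D_{k+1}$ be the new hole chosen in $\Delta_k$, and choose $\Delta_{k+1}$.

If $k<l$, then $D_l\subset\Delta_k$, so $n(D_l)=n(\Delta_k)$ for steps avoiding $\Delta_k$.
The families $\dd_{k+1},\dots,\dd_l$ remove probability less than $p_k$. This proves (\ref{en:holes2}).
\end{proof}

\section{$L^2$--tools}\label{sec:tools}

Throughout this section $\Lambda$ is an unramified Riemann domain over $\Sigma$, not necessarily
connected, and $\gamma$ also denotes an automorphism of $\Lambda$ lying over $z\mapsto z+i$.
We fix $\gamma$--invariant sets $S\subset X\subset\Lambda$ such that $S/\gamma$ is compact and
$X/\gamma$ is open and relatively compact in $\Lambda/\gamma$. We also fix a tame homogeneous
function $\psi$ near $\overline X$ whose zero set in $\overline X$ is $S$. Put
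$X_j=X\cap\{j<y<j+1\}$ and $\partial=\partial/\partial z$. Norms are $L^2$--norms with respect to
$dx\,dy$.

Let $G$ be the Green function of $-\Delta$ on $\inter S$, extended by zero. The basic assumption
is that for some $s\in\nn$ and $o\in\inter S$
\begin{equation}\label{eq:green}
\limsup_{j\to+\infty}\Big(\int_{X_j}G(o,\cdot)\Big)^{1/j}>2^{-s}.
\end{equation}

\subsection{A family of weighted problems}

For $1\le\tau<\infty$ let $\hh_\tau$ be the completion of $C_0^\infty(X)$ with respect to
\[
q_\tau(v,\phi)=\int_X\partial v\,\overline{\partial\phi}\;e^{2\tau\psi},\qquad q_\tau(v)=q_\tau(v,v).
\]
With $u=e^{\tau\psi}v$, integration by parts gives
\begin{equation}\label{eq:identity}
q_\tau(v)=\|u_z-\tau\psi_zu\|^2=\|u_{\bar z}+\tau\psi_{\bar z}u\|^2+2\tau\int_X\psi_{z\bar z}|u|^2 .
\end{equation}
Moreover, $2\big|\partial|u|\big|\le|u_z-\tau\psi_zu|+|u_{\bar z}+\tau\psi_{\bar z}u|$, and
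horizontal segments in $X$ have length at most $2$. So, with $C$ independent of $\tau$,
\begin{equation}\label{eq:basic}
\|\nabla v\|^2+\|u\|^2+\big\|\nabla|u|\big\|^2+\tau\int_X\psi_{z\bar z}|u|^2\le Cq_\tau(v).
\end{equation}
For $\tau=\infty$ let $\hh_\infty=\{v\in W^1_0(X):v=0\text{ a.e.\ off }S\}$, and read $e^{\tau\psi}$
as $1$. Then $4q_\infty$ is the Dirichlet form. For $F,f\in L^2(X)$ and $1\le\tau\le\infty$ there is
a unique $v\in\hh_\tau$ with
\begin{equation}\label{eq:problem}
q_\tau(v,\phi)=\int_X(F\,\overline{\partial\phi}+f\bar\phi)e^{\tau\psi},\qquad\phi\in\hh_\tau .
\end{equation}
We record its values on $X_j$ by
\[
d_j(v)=(e^{\tau\psi}v,\ e^{\tau\psi}\partial v)\circ\gamma^j\in E:=L^2(X_0)\oplus L^2(X_0).
\]

\begin{lemma}\label{lem:limit}
Let $\tau_\nu\to\infty$, the value $\tau_\nu=\infty$ being allowed. Let $(F_\nu,f_\nu)\to(F,f)$
weakly in $L^2$, all these functions vanishing for $y>j-1$. Let $v_\nu\in\hh_{\tau_\nu}$ and
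$v\in\hh_\infty$ be the corresponding solutions of {\rm(\ref{eq:problem})}.
Then $d_j(v_\nu)\to d_j(v)$ in norm.
\end{lemma}

\begin{proof}
Put $u_\nu=e^{\tau_\nu\psi}v_\nu$ and $g_\nu=e^{\tau_\nu\psi}\partial v_\nu$. By (\ref{eq:basic}),
$g_\nu$ is bounded in $L^2$, and $v_\nu$, $|u_\nu|$ are bounded in $W_0^1(X)$. Pass to a subsequence
along which the last two converge weakly, hence in $L^2$ on sets where $y$ is bounded.
Since $\psi_{z\bar z}>0$ off $S$, (\ref{eq:basic}) shows that the limit of $|u_\nu|$ vanishes off $S$.
So the limit of $v_\nu$ lies in $\hh_\infty$. Testing (\ref{eq:problem}) with compactly supported
members of $\hh_\infty$, we see that this limit is $v$. As $\psi=0$ on $S$, we get $u_\nu\to v$ in $L^2$
where $y$ is bounded, and $g_\nu\to\partial v$ weakly on $S$.

Let $\theta(y)$ be a real cutoff with compact support in $\{y>j-1\}$, equal to $1$ on $X_j$.
Testing with $\theta^2v_\nu$ and $\theta^2v$ gives
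\[
\|\theta g_\nu\|^2=-2\int\theta g_\nu\overline{u_\nu\partial\theta}\longrightarrow
-2\int\theta\,\partial v\,\overline{v\,\partial\theta}=\|\theta\partial v\|^2 .
\]
Since $\partial v=0$ off $S$, it follows that $\|\theta(g_\nu-\partial v)\|\to0$.
\end{proof}

Fix $f\ge0$ in $C_0^\infty(\inter S)$, radial on a small disc around $o$, with $\int f=1$.
From now on $v_\tau$ is the solution of (\ref{eq:problem}) with this $f$ and $F=0$.
It is smooth on $X$, and $e^{2\tau\psi}\partial v_\tau$ is holomorphic off $\supp f$ when $\tau<\infty$.
Fix also a smooth function $\theta_0(y)$ equal to $0$ for $y\le\frac13$ and to $1$ for $y\ge\frac23$.

\begin{lemma}\label{lem:slow}
If {\rm(\ref{eq:green})} holds, then for all large finite $\tau$
\[
\sum_{j\ge1}4^{sj}\,\|e^{\tau\psi}\partial v_\tau\|_{X_j}^2=\infty .
\]
\end{lemma}

\begin{proof}
We use an invariant cone, as in the Poincar\'e--Perron theorem on difference equations.
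For $(u,g)\in E$ solve (\ref{eq:problem}) with the data
$(u\,\partial\theta_0,\,-g\,\overline{\partial\theta_0})$, and let $T_\tau(u,g)$ be $d_2$ of the solution.
By Lemma~\ref{lem:limit}, $T_\infty$ is compact and $T_\tau\to T_\infty$ in operator norm.
If $v\in\hh_\tau$ solves the homogeneous equation on $\{y>0\}$, then the solution belonging to
$d_0(v)$ is $\theta_0v$. Since $q_\tau(v)=q_{2\tau}(v\circ\gamma)$, we obtain
\begin{equation}\label{eq:recursion}
d_{j+2}(v_\tau)=T_{2^j\tau}\,d_j(v_\tau)
\end{equation}
for all $\tau$ and all $j\ge0$ with $\supp f\subset\{y<j-1\}$.

The function $v_\infty$ is real, and testing with its negative part shows that $v_\infty\ge0$.
As $-\Delta v_\infty=4f$ on $\inter S$, we get $v_\infty\ge G(o,\cdot)$ off $\supp f$.
So by (\ref{eq:green}) there is $j$ as above such that $d=d_j(v_\infty)$ satisfies
$r:=\limsup_m\|T_\infty^md\|^{1/m}>4^{-s}$. Choose $4^{-s}<r_1<r_2<r$ so that $T_\infty$ has no
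spectrum in $\{r_1\le|\lambda|\le r_2\}$. Let $E=E_+\oplus E_-$ be the spectral decomposition, with
$E_+$ the finite dimensional outer part. In an equivalent norm $|\cdot|$ we have
$|T_\infty\xi|\ge r_2|\xi|$ on $E_+$ and $|T_\infty\xi|\le r_1|\xi|$ on $E_-$.

The projection $(u,g)\mapsto g$ is injective on $E_+$. Indeed, each member of $E_+$ is $d_2(v)$ for
some $v\in\hh_\infty$. If $\partial v=0$ on $X_2$, then $\bar v$ is holomorphic there.
Moving horizontally we see that each component of $X_2$ meets $X\setminus S$, where $v=0$.
So $v=0$ on $X_2$. Hence, for small $\delta$, we have $\|g\|\ge c|\xi_+|$ for all $\xi=(u,g)$ in the
open cone $\mathcal K=\{|\xi_-|<\delta|\xi_+|\}$.

For all large $\tau$ the operator $T_\tau$ maps $\mathcal K$ into itself and satisfies
$|(T_\tau\xi)_+|\ge r_1|\xi_+|$ there. Since $d_+\ne0$, some $T_\infty^md=d_{j+2m}(v_\infty)$ lies in
$\mathcal K$. By Lemma~\ref{lem:limit} so does $d_{j+2m}(v_\tau)$ for all large $\tau$.
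Now (\ref{eq:recursion}) bounds the series from below by a positive multiple of
$\sum_m(4^sr_1)^{2m}=\infty$.
\end{proof}

\begin{lemma}\label{lem:weights}
The maps $\tau\mapsto e^{\tau\psi}v_\tau$ and $\tau\mapsto e^{\tau\psi}\partial v_\tau$ are smooth
from $(1,\infty)$ to $L^2(X)$. For all $k,m$ the norms
\[
\|(1+\psi)^k\partial_\tau^m(e^{\tau\psi}v_\tau)\|,\qquad
\|(1+\psi)^k\partial_\tau^m(e^{\tau\psi}\partial v_\tau)\|
\]
are locally bounded in $\tau$.
\end{lemma}

\begin{proof}
First replace $X$ by $X\cap\{|y|<n\}$, where $\psi$ is bounded. The constants below do not depend
on $n$. Let $v$ solve (\ref{eq:problem}), and let $u=e^{\tau\psi}v$ and $\omega=(k^2+\psi)^k$, $k\ge1$.
Tameness gives $|\partial\omega|^2\le\frac12\omega^2\psi_{z\bar z}$. So
$\|u\,\partial\omega\|^2\le\frac14q_\tau(\omega v)$ by (\ref{eq:identity}). Since
\[
\Re q_\tau(v,\omega^2v)=q_\tau(\omega v)-\|u\,\partial\omega\|^2,
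\]
(\ref{eq:problem}) and (\ref{eq:basic}) yield
\begin{equation}\label{eq:weighted}
\|\omega e^{\tau\psi}v\|+\|\omega e^{\tau\psi}\partial v\|\le C(\|\omega F\|+\|\omega f\|).
\end{equation}
On the truncated surface $v_\tau$ is a smooth function of $\tau$. For $m\ge1$ its $m$-th derivative
solves (\ref{eq:problem}) with $f=0$ and
$F=-\sum_{i<m}\binom mi(2\psi)^{m-i}e^{\tau\psi}\partial(\partial_\tau^iv_\tau)$.
So the bounds follow from (\ref{eq:weighted}) by induction on $m$, for all $k$ at once.
The truncated solutions are orthogonal projections of $v_\tau$ onto increasing subspaces with dense
union in $\hh_\tau$. So they converge to $v_\tau$ for each $\tau$, and the smoothness and the bounds
pass to the limit.
\end{proof}

\subsection{A singular solution}

We shall use the following theorem of Kohn.

\begin{theorem}[\cite{bib:koh}, {\cite[Section~6.1]{bib:che-sha}}]\label{thm:kohn}
On a smooth bounded pseudoconvex domain in $\cc^n$, every $\dbar$--closed $(0,1)$--form which is
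smooth up to the boundary equals $\dbar f$ for some $f$ smooth up to the boundary.
\end{theorem}

\begin{proposition}\label{prop:criterion}
Let $\Omega\subset\cc^2$ be a smooth bounded pseudoconvex domain. Let $\gamma$ act on $X\times\cc$ by
$(\zeta,W)\mapsto(\gamma\zeta,2W)$. Suppose that, for some $\eta>0$, the manifold
$\{(\zeta,W)\in X\times\cc:|W|<\eta2^y\}/\gamma$ is biholomorphic to an open subset of $\cc^2$ in which
$\Omega$ is given by $\Im W+\psi(\zeta)<0$. If {\rm(\ref{eq:green})} holds, then
$P_\Omega(C^\infty(\overline\Omega))\not\subset W^s(\Omega)$.
\end{proposition}

\begin{proof}
Shrinking $X$, we may assume that $\psi<\eta2^y/4$. Put $\kappa=W+i\psi$, so that $\Omega$ is given by
$\Im\kappa<0$. The field $L=\partial_z-2i\psi_z\partial_W$ is $\gamma$--invariant and divergence free,
and $L(\Im\kappa)=0$. Take $\tau_0>1$ so large that Lemma~\ref{lem:slow} holds for $\tau\ge\tau_0$,
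and take $0\not\equiv a\in C_0^\infty(\tau_0,2\tau_0)$. On $\{\Im\kappa<0\}$ define
\[
U=\sum_{j\in\zz}U_j,\qquad
U_j=2^j\int a(\tau)\,u_\tau(\gamma^j\zeta)\,e^{-i2^j\tau\kappa}\,d\tau,\qquad
u_\tau=\theta_0e^{\tau\psi}v_\tau .
\]
Over a compact subset of $X$ the terms with $j\ll0$ vanish. We have $U\circ\gamma=U/2$ and
\[
LU_j=2^j\int a(\tau)\,g_\tau(\gamma^j\zeta)\,e^{-i2^j\tau\kappa}\,d\tau,\qquad
g_\tau=e^{\tau\psi}\partial(\theta_0v_\tau).
\]
Since $g_\tau e^{-i\tau\kappa}=e^{2\tau\psi}\partial(\theta_0v_\tau)e^{-i\tau W}$, locally all but
finitely many of the $LU_j$ are holomorphic. Different $j$ contribute disjoint intervals of
frequencies. So on $Z=X_0\times\{\Im\kappa<0\}$ Plancherel's theorem gives, for $m\ge0$,
\begin{equation}\label{eq:plancherel}
\int_Z|\partial_W^mLU|^2=\pi\sum_j\int|a(\tau)|^2(2^j\tau)^{2m}\|g_\tau\|^2_{X_j}\frac{d\tau}\tau .
\end{equation}
This is finite for $m=0$, and in the same way $U\in L^2(Z)$. For $m=s$ it is infinite by
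Lemma~\ref{lem:slow}.

We claim that the singularities of $U$ lie on $S\times\{0\}$. Fix $c>0$ and use
Lemma~\ref{lem:weights}. Where $|\kappa|\ge c$, integrating by parts $n$ times in $\tau$ gains the
factor $|2^j\kappa|^{-n}$. Where $\psi\ge c$, we have $\psi\circ\gamma^j\ge c2^j$, and the weight
$(1+\psi)^n$ gains the factor $2^{-nj}$. Hence on
\[
Z_c=Z\cap(\{|\kappa|\ge c\}\cup\{\psi\ge c\})
\]
the norms of $U_j$ and of $\partial_W^sLU_j$ are $O(2^{-nj})$ for every $n$. In particular
\begin{equation}\label{eq:infinite}
\partial_W^sLU\notin L^2(Z\setminus Z_c),\qquad c>0 .
\end{equation}
For large $j$, the function $u_\tau\circ\gamma^j$ solves an equation with principal part $\Delta$
whose other coefficients are $O(4^j)$, together with their derivatives. By interior elliptic
estimates, each derivative of $U_j$ is bounded on $\{\Im\kappa\le0\}$ by a power of $2^j$, locally
uniformly in $\zeta$. Interpolation with the $L^2$--bounds shows that $\sum U_j$ converges with all
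derivatives, up to the boundary, near every point outside $S\times\{0\}$. This proves the claim.

Let $\theta$ be a smooth $\gamma$--invariant cutoff, equal to $1$ near $S\times\{0\}$, with compact
support in the given open subset of $\cc^2$. Then
\[
g=L(\theta U)\,dz\wedge dW
\]
is a well defined square integrable $(2,0)$--form on $\Omega$. By the claim, and since almost all
$LU_j$ are holomorphic, $\dbar g$ is smooth on $\overline\Omega$. By (\ref{eq:infinite}),
$g\notin W^s(\Omega)$.

Let $h\,dz\wedge dW$ be a square integrable holomorphic form on $\Omega$. Let $\vartheta$ be smooth
on $\rr$, with $\vartheta=1$ on $(-\infty,-2]$ and $\vartheta=0$ on $[-1,\infty)$, and put
$\vartheta_\epsilon=\vartheta(2^{-y}\Im\kappa/\epsilon)$. Since $L(\Im\kappa)=0$, the functions
$L\vartheta_\epsilon$ are uniformly bounded, and they tend to zero pointwise on $\Omega$.
As $L\bar h=0$,
\[
\int_\Omega L(\theta U)\,\bar h\,\vartheta_\epsilon
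=-\int_\Omega\theta U\,\bar h\,L\vartheta_\epsilon\longrightarrow0 .
\]
Identify $(2,0)$--forms with functions by the coordinates of $\cc^2$. We have shown that $P_\Omega g=0$.
By Theorem~\ref{thm:kohn} there is $g_0\in C^\infty(\overline\Omega)$ with $\dbar g_0=\dbar g$.
Then $P_\Omega g_0=g_0-g\notin W^s(\Omega)$.
\end{proof}

\section{A domain without discs in the boundary}

Fix the data of Proposition~\ref{prop:holes}. Choose powers of two $2\le N_1<N_2<\cdots$ and an
integer $s$ with
\begin{equation}\label{eq:s}
N_k\ge2^k\log(1/p_k),\qquad 2^{-s}<p_0/e .
\end{equation}
Let $H_l\subset\Sigma$ be the union of $\{|x|>\frac13\}$ and the interiors of all $D+ij$ with
$D\in\dd_1\cup\dots\cup\dd_l$, $j\in\zz$.

The masses will be given by integral powers of two $b_1,b_2,\dots$. Put $m_{D_k}=b_k$, and $m_D=4b_k$
for the other $D\in\dd_k$. Summing over $D\in\dd_1\cup\dots\cup\dd_l$, define
\[
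h_l=\sum m_Dh_D,\qquad \psi_l=\Phi_0+\sum m_D\psi_D,\qquad \Phi_l=\Re h_l+\psi_l .
\]
Thus $\Phi_l$ is smooth and subharmonic, $\Delta\Phi_l>0$ on $H_l$, and
\begin{equation}\label{eq:absorb}
\Im w+\Phi_l=\Im(w+ih_l)+\psi_l .
\end{equation}
Put $\eta_0=\frac1{16}$ and $\eta_k=2^{-N_k-4}b_k$. We always take $b_k$ so small that
\begin{equation}\label{eq:small}
8\,\#\dd_k\,(M_k+1)\,b_k\le4^{-k}\eta_{k-1},\qquad
|h_k-h_{k-1}|\le4^{-k}\eta_{k-1}2^y\ \text{ on }\Sigma\setminus H_k .
\end{equation}
In particular $\eta_k$ decreases and $b_{k-1}\in4b_k\zz$.

Let $\Lambda_l$ be the Riemann domain of all germs of $t-ih_l$, where $t$ is a dyadic rational.
It covers $\Sigma$ without the centers of the holes, and $\gamma$ acts on it. If $\lambda(\zeta)$ is
the value of the germ $\zeta$, then $\zeta\mapsto(z,\lambda(\zeta))$ maps $\Lambda_l$ injectively into
$\Sigma\times\cc$. Off the slits $\Lambda_l$ consists of sheets with \emph{labels} $t$.
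Crossing the slit of $D+ij$ changes the label by $\pm2^jm_D$, and $\gamma$ doubles it.

Draw the lines $y\in\zz$ and the horizontal lines through the centers of the holes in $H_l$.
They divide $\Sigma\setminus\overline{H_l}$ into open \emph{cells}. The components of the parts of these
lines outside $H_l$ are the \emph{edges}. They are disjoint compact segments, and at both ends of an
edge its line enters $H_l$ transversally. A lift to $\Lambda_l$, with label $t$, of a cell in
$\{j<y<j+1\}$ is \emph{selected} if $u=2^{-j}t$ satisfies
\begin{equation}\label{eq:selected}
u\in b_l\zz,\qquad|u|\le\tfrac18,\qquad\dist(u,\tfrac12b_k\zz)\ge\eta_k\quad(1\le k<l).
\end{equation}
Let $S_l\subset\Lambda_l$ be the union of the closures of the selected cells. It is $\gamma$--invariant,
$S_l/\gamma$ is compact, and by (\ref{eq:small}) the image of $S_l$ lies in $\{R<\frac12\}$.

\begin{theorem}\label{thm:main}
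There are a bounded pseudoconvex domain $\Omega\subset\cc^2$ with $C^\infty$ boundary, a number
$s\in\nn$ and a function $f\in C^\infty(\overline\Omega)$ such that $\partial\Omega$ contains no
nonconstant analytic disc and $P_\Omega f\notin W^s(\Omega)$. In particular, neither $P_\Omega$ nor the
$\dbar$--Neumann operator on $(0,1)$--forms is globally regular.
\end{theorem}

\begin{proof}
We use Propositions~\ref{prop:bumps} and~\ref{prop:green} below. Define inductively
\[
\rho_l=\Im w+\Phi_l+2^y\chi(R-1)+\beta_1+\dots+\beta_l,\qquad\Omega_l=\{\rho_l<0,\ R<2\}/\gamma ,
\]
choosing first $b_l$ and then the function $\beta_l$ of Proposition~\ref{prop:bumps}.
On $\{R\le2\}$ the difference $2^{-y}(\rho_l-\rho_{l-1})$ is nonnegative, and its $C^l$--norm can be
made as small as we please. We take these norms so small that $\rho_l\to\rho$ and $\Phi_l\to\Phi$
in $C^\infty$, and that all $\Omega_l$ and $\Omega=\{\rho<0,\ R<2\}/\gamma$ are smooth domains
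(Proposition~\ref{prop:base}). We also make sure that Proposition~\ref{prop:bumps}~(\ref{en:bumps2})
for $\beta_k$ applies to $\Phi_l$, $l\ge k$, and to $\Phi$.

Where $R>1$ the function $\rho$ is strictly plurisubharmonic. The $\beta_k$ have disjoint supports.
So at boundary points with $R\le1$ we have $\rho_w\ne0$, and the Levi form on the complex tangent
vector $(1,V_w)$ is at least $\frac12\Phi_{z\bar z}$. Thus $\Omega$ is pseudoconvex, and so is every $\Omega_l$.

Suppose that $\partial\Omega$ contains a nonconstant analytic disc. Shrinking it, we may assume that it is
immersed. The Levi form vanishes along it. So on the disc $R\le1$ and $z\notin\bigcup_lH_l$.
This union is dense in $\Sigma$, so $z$ is constant on the disc. Then $\rho_w=0$ there, a contradiction.

By Proposition~\ref{prop:bumps}~(\ref{en:bumps3}), Proposition~\ref{prop:green} and
Proposition~\ref{prop:criterion}, there is $f_l\in C_0^\infty(\cc^2)$ with
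$P_{\Omega_l}f_l\notin W^s(\Omega_l)$. Here $s$ is the number in (\ref{eq:s}), the same for all $l$.
Let $K_l\subset\Omega_l$ be given by Lemma~\ref{lem:stable}. As a last requirement, we take the
perturbations after the $l$-th one so small that $K_l\subset\Omega$. Since $\Omega\subset\Omega_l$,
\[
\|P_\Omega f_l\|_{W^s(\Omega)}>l\|f_l\|_{C^l(\overline\Omega)},\qquad l\ge1 .
\]
By the closed graph theorem, $P_\Omega$ does not map $C^\infty(\overline\Omega)$ into $W^s(\Omega)$.
\end{proof}

The purpose of $\beta_l$ is to cut $S_l$ off from the rest of its leaf by strictly pseudoconvex points.

\begin{proposition}\label{prop:bumps}
Let $b_1,\dots,b_l$ and $\beta_1,\dots,\beta_{l-1}$ be already chosen. There is a smooth homogeneous
function $\beta\ge0$ on $\Sigma\times\cc$ such that, for all small $\epsilon>0$, the function
$\beta_l=\epsilon\beta$ has the following properties.
\begin{enumerate}
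\item\label{en:bumps1} Its support lies in $\{R<\frac12\}$ and is disjoint from $\supp\beta_k$, $k<l$.
For each point of the support there are $j\in\zz$ and $t\in2^jb_l\zz$ with $|y-j-\frac12|<1$ and
$|w+ih_l(z)-t|\le2^j\eta_l/8$. On a slit this holds for both values of $h_l$.
\item\label{en:bumps2} Let $\Phi-\Phi_l$ be smooth, homogeneous and subharmonic, with
$2^{-y}|\nabla(\Phi-\Phi_l)|$ sufficiently small for $|x|\le\frac12$. Put $\rho=\Im w+\Phi+\beta_l$.
Then on $\supp\beta_l$ we have $\rho_w\ne0$, and $\mathcal L\rho(V)\ge\frac12\Phi_{z\bar z}$ for the
vector $V=(1,V_w)$ with $\rho_z+\rho_wV_w=0$.
\item\label{en:bumps3} There are $X$ and $\psi$ as in Section~\ref{sec:tools}, with $\Lambda=\Lambda_l$
and $S=S_l$, such that near the image of $S_l$ the domain $\Omega_l$ has the form required in
Proposition~\ref{prop:criterion}.
\end{enumerate}
\end{proposition}

\begin{proof}
First, the image of $S_l$ misses $\supp\beta_k$ for $k<l$. Indeed, suppose that a common point lies in
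the closure of a selected cell in $\{j'<y<j'+1\}$ with label $t'$. Take $j$ and $t$ from
(\ref{en:bumps1}) for $\beta_k$. Then $|j-j'|\le1$, so $2^{-j'}t\in\frac12b_k\zz$. By (\ref{eq:small}),
\[
|t'-t|\le2^j\eta_k/8+|h_l-h_k|\le2^{j'}(\eta_k/4+\eta_k/6).
\]
This contradicts (\ref{eq:selected}).

By compactness, $(\zeta,W)\mapsto(z,\lambda(\zeta)+W)$ is an equivariant biholomorphism of an invariant
neighborhood $\mathcal U$ of $S_l\times\{0\}$ onto an open subset of $\{R<\frac12\}$ disjoint from the
earlier supports. By (\ref{eq:absorb}), $\Im w+\Phi_l=\Im W+\psi_l$ on $\mathcal U$.

Consider a lifted edge with exactly one of its two adjacent cells selected. Modulo $\gamma$ there are
finitely many such edges. Say that it lies over $[x_1,x_2]+iy_0$ and that the unselected cell is above
it; the other case is symmetric. For $0<\delta'\ll\delta\ll1$, lift along the edge the rectangle
\[
x_1-3\delta\le x\le x_2+3\delta,\qquad0\le y-y_0\le\delta' .
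\]
Its parts with $x\le x_1-\delta$ and $x\ge x_2+\delta$ lie over $H_l$. Over the rectangle put
\[
\beta=\chi\big(r(z)-k_1(x)-k_2(W)\big),\qquad r=e^{\pi x/\delta'}\sin\frac{\pi(y-y_0)}{\delta'} .
\]
Here $k_1,k_2\ge0$ are smooth, $k_1=0$ on $[x_1-\delta,x_2+\delta]$, and $k_2=0$ near $0$. They exceed
$\max r$ outside $[x_1-2\delta,x_2+2\delta]$ and outside a small disc, respectively.
Extended by zero, $\beta$ is smooth. We do this for one edge in each $\gamma$--orbit and extend by
homogeneity. If the rectangles and the discs are small, the pieces have disjoint supports in
$\mathcal U$, and (\ref{en:bumps1}) holds.

(\ref{en:bumps2}) Write $V=(1,V_W)$ in the coordinates $(z,W)$. Then $\rho_W=\frac1{2i}+O(\epsilon)$ and
\[
\mathcal L\rho(V)=\Phi_{z\bar z}+\epsilon\mathcal L\beta(V),\qquad
|V_W|\le C\big(|\nabla\psi_l|+|\nabla(\Phi-\Phi_l)|+\epsilon\big).
\]
The function $r$ is harmonic and $r_z\ne0$. So by (\ref{eq:chi}) there is $c>0$ such that, for
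$x_1-\delta<x<x_2+\delta$ and $|V_W|\le c$,
\[
\mathcal L\beta(V)=\chi''\,|r_z-(k_2)_WV_W|^2-\chi'\,(k_2)_{W\overline W}|V_W|^2\ge0 .
\]
Since $\nabla\psi_l=0$ off $H_l$, this applies on the whole piece except over a compact subset of $H_l$
which does not depend on $\epsilon$ or $\Phi$. There $\Phi_{z\bar z}\ge(\Phi_l)_{z\bar z}$ has a positive
lower bound, which absorbs $\epsilon\mathcal L\beta(V)$.

(\ref{en:bumps3}) Let $X$ be a small invariant neighborhood of $S_l$ and put
$\psi=\psi_l+\beta_l(\cdot,0)$. For $\zeta\in X$ and small $2^{-y}|W|$ we have $\rho_l=\Im W+\psi$.
Near $\overline X$ the functions $k_1$ vanish, and $\overline X$ enters the holes only near their
boundaries. So $\psi$ is a sum of tame functions. It vanishes on $S_l$. A point close to $S_l$ but not in
it lies either over $H_l$, where $\psi_l>0$, or inside one of the rectangles, where $r>0$.
\end{proof}

\begin{proposition}\label{prop:green}
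For every $l\ge1$ the set $S=S_l$ satisfies {\rm(\ref{eq:green})} with $s$ from {\rm(\ref{eq:s})}.
\end{proposition}

\begin{proof}
Start Brownian motion at $0$ and lift it to $\Lambda_l$ with initial label $0$. For $j\ge0$, its
$j$-th piece is the part between the first visits to $y=j$ and to $y=j+1$, translated by $-ij$.
Along this piece put $u=2^{-j}t$, where $t$ is the current label, and let $u_j$ be the initial value
of $u$. Call the piece \emph{good} if it is an $l$--admissible step with the parities prescribed
in Lemma~\ref{lem:number} below.

Suppose that the $j$-th piece is $l$--admissible. It does not meet the slits of the holes $D_m-i$.
So each crossing of a slit belonging to $\dd_m$ changes $u$ by $\pm b_m$ in the case of $D_m$, and by
$\pm2b_m$ or $\pm4b_m$ otherwise. By (\ref{eq:small}), at all times and on both sides of a slit,
\begin{equation}\label{eq:jumps}
u=u_j+a_1+\dots+a_l,\qquad a_m\in b_m\zz,\qquad|a_m|\le4^{-m}\eta_{m-1} .
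\end{equation}
At the end of the piece
\begin{equation}\label{eq:end}
a_m\equiv n(D_m)\,b_m\pmod{2b_m},\qquad u_{j+1}=u/2 .
\end{equation}
Put $J=N_l+2$, and suppose that $j\ge J$ and that the pieces $0,\dots,j$ are good.
By Lemma~\ref{lem:number}, the numbers $u$, $2u$ and $u_{j+1}$ satisfy (\ref{eq:selected}).
Hence every lifted cell whose closure is met during the $j$-th piece is selected, and during this
piece the motion stays in $\inter S_l$.

Given that the previous pieces are good, Proposition~\ref{prop:holes}~(\ref{en:holes2}) shows that
the $j$-th one is good with probability at least $p_k$ if $j\equiv N_k/2\pmod{N_k}$ with $1\le k<l$,
and at least $p_0$ otherwise. Let $o\in\inter S_l$ be the end of some sequence of $J+1$ good pieces.
By the strong Markov property and (\ref{eq:s}), the next $n$ pieces are good with probability at least
\[
p_0^n\prod_{1\le k<l}p_k^{\,1+n/N_k}\ge c_l\,(p_0/e)^n,\qquad c_l>0 .
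\]
There is $\epsilon>0$ such that, with probability at least $1-\frac12\min_{0\le k<l}p_k$, the $j$-th
piece spends at least time $\epsilon$ in $\{j<y<j+1\}$. Up to a constant factor,
$\int_{X_j}G(o,\cdot)$ is the expected time spent in this band before leaving $\inter S_l$.
So it is at least $c_l'(p_0/e)^j$ for large $j$, with $c_l'>0$, and $p_0/e>2^{-s}$.
\end{proof}

\begin{lemma}\label{lem:number}
Let $u_0=0$, and let $u$ evolve according to {\rm(\ref{eq:jumps})} and {\rm(\ref{eq:end})}.
In the $j$-th piece prescribe the parities as follows:
\begin{enumerate}
\item\label{en:num1} $u_j+n(D_l)b_l\in2b_l\zz$;
\item\label{en:num2} if $j\equiv N_k/2\pmod{N_k}$ with $1\le k<l$, then
$\dist(u_j+n(D_k)b_k,\,2b_k\zz)\ge b_k/2$.
\end{enumerate}
Such parities always exist, and {\rm(\ref{en:num2})} concerns at most one $k$.
For $j\ge N_l+2$, throughout the $j$-th piece
\[
u\in b_l\zz,\qquad|u|\le\tfrac1{16},\qquad\dist(u,\tfrac14b_k\zz)\ge\eta_k\quad(1\le k<l).
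\]
\end{lemma}

\begin{proof}
The residue classes in (\ref{en:num2}) are disjoint because the $N_k$ are distinct powers of two.
One of the numbers $u_j$, $u_j+b_k$ has distance at least $b_k/2$ from $2b_k\zz$.
If $u_j\in b_l\zz$, then (\ref{en:num1}) can be satisfied, and it gives $u_{j+1}\in b_l\zz$, since
$b_m\in2b_l\zz$ for $m<l$. Next, $\sum|a_m|\le\eta_0/3$. So $|u_j|\le\eta_0/3$ by induction, and
$|u|\le\eta_0$.

Fix $k<l$ and put $\delta=\eta_k/12$. Then $a_1+\dots+a_k\in b_k\zz$ and $\sum_{m>k}|a_m|\le\delta$.
Consequently, for all $j,n\ge0$,
\[
\dist(u_{j+1},2^{-n-1}b_k\zz)\ge\tfrac12\big(\dist(u_j,2^{-n}b_k\zz)-\delta\big).
\]
If $j_0\equiv N_k/2\pmod{N_k}$, then (\ref{en:num2}) gives $\dist(u_{j_0+1},b_k\zz)\ge b_k/4-\delta$.
By induction,
\[
\dist(u_{j_0+1+n},2^{-n}b_k\zz)\ge2^{-n-2}b_k-\delta .
\]
Every $j\ge N_l+2$ is of the form $j_0+1+n$ with such a $j_0\ge0$ and $2\le n\le N_k+1$.
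So throughout the $j$-th piece
\[
\dist(u,\tfrac14b_k\zz)\ge2^{-N_k-3}b_k-2\delta=2\eta_k-2\delta\ge\eta_k .\qedhere
\]
\end{proof}

\begin{remark}
The domain $\Omega$ can be taken arbitrarily close in $C^\infty$ to the flattened worm $\Omega_0$.
Its strictly pseudoconvex boundary points are dense. By \cite{bib:liu-str} and \cite{bib:koh-nir},
its Diederich--Forn\ae ss index is smaller than one and its $\dbar$--Neumann operator is not compact.
\end{remark}

\begin{remark}
We have not tried to make $s$ small. It would be interesting to know whether, for every $s>0$,
there is a smooth bounded pseudoconvex domain in $\cc^2$ without discs in the boundary such that
$P_\Omega(C^\infty(\overline\Omega))\not\subset W^s(\Omega)$.
\end{remark}

\end{document}
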